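\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{algo}[thm]{Algorithm}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand\Q{\mathbb{Q}}
\newcommand\Qb{\overline{\mathbb{Q}}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\BP{\mathbb{P}}
\newcommand\cK{\mathcal{K}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\Log{\operatorname{Log}}

\begin{document}

\title[Comparing Compositions in Polynomial Time]{Comparing Compositions of Rational Functions in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic polynomial-time algorithm that decides whether two compositions of non-constant rational functions over a number field are equal. The degrees of the compositions and the sizes of their coefficients can be exponential in the length of the input. The main ingredient is a polynomial bound for the heights of all factors of such a composition, up to M\"obius transformations.
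\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $K$ be a number field and let $f_1,\dots,f_n,g_1,\dots,g_m\in K(x)$ be non-constant. We consider the problem of deciding whether
\[ F=f_1\circ\dots\circ f_n \qquad\text{and}\qquad G=g_1\circ\dots\circ g_m \]
are equal. This is the word problem for rational functions under composition. In the language of algebraic complexity, it is identity testing for a pair of straight-line programs with one register each. There are many non-trivial identities: power maps, Chebyshev polynomials and Latt\`es maps come in commuting families, and $x^k\circ(xR(x^k))=(xR(x)^k)\circ x^k$ for every~$R$.

Expanding $F$ and~$G$ takes exponential time. Evaluation at a random point modulo a random prime gives a randomized polynomial-time test~\cite{Schwartz,IbarraMoran}. Removing the randomness for general straight-line programs would imply new circuit lower bounds~\cite{KI}, and programs with three registers already simulate all arithmetic formulas~\cite{BenOrCleve}. Cornulier~\cite[\S5]{Cornulier} showed that finitely generated semigroups of dominant rational self-maps of affine space have a solvable word problem, and he raised the question of polynomial time for groups of birational maps. In dimension one this is easy for groups, but not for semigroups.

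Some special cases are understood. For monomials, the problem amounts to testing a multiplicative relation, which Ge~\cite{Ge} does in polynomial time. Various criteria ensure that given maps satisfy no relation at all~\cite{JiangZieve,BHPT,Hindes}. The relations among polynomials are described by Ritt's theory~\cite{Ritt,ZieveMueller}, but its main theorems fail for rational functions. We know of no earlier deterministic algorithm for the general problem that runs in less than exponential time.

Here we solve the problem without randomness, without unproved hypotheses and without classifying the relations. We assume that $K$ is given by the minimal polynomial of a generator and that the functions are given by dense lists of coefficients.

\begin{thm}\label{T:main}
There is a deterministic algorithm that, given a number field~$K$ and non-constant $f_1,\dots,f_n,g_1,\dots,g_m\in K(x)$ of total bit length~$s$, decides whether
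\[ f_1\circ\dots\circ f_n=g_1\circ\dots\circ g_m \]
using $s^{O(1)}$ bit operations.
\end{thm}

The field and the degrees are part of the input. In particular, every finitely generated semigroup of non-constant rational functions with algebraic coefficients has a polynomial-time word problem, uniformly in the generators.

If $F=G$, then the two compositions bound an $n\times m$ grid of commuting squares of maps of low degree, each square being a component of a fiber product. Such diagrams are a standard tool in the study of decompositions, see for instance~\cite{Pakovich}, and filling them in square by square is an analogue of Dehornoy's word reversing~\cite{Dehornoy}. The difficulty is that each square may multiply the size of the coefficients. We control this growth by the following bound, in which $h$ is the logarithmic Weil height and the implied constant is absolute.

\begin{thm}\label{T:height}
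Let $f_1,\dots,f_n\in\Qb(x)$ be non-constant, of degree at most~$d$ and height at most~$H$. Suppose that $f_1\circ\dots\circ f_n=U\circ u\circ V$ in $\Qb(x)$, with $\deg u=e$. Then there are M\"obius transformations $\mu,\nu$ such that
\[ h(\mu\circ u\circ\nu)\ll e^2nd\,\bigl(n(H+1)+\log d\bigr). \]
\end{thm}

General bounds for covers in terms of their degree and branch points, such as~\cite{BiluStrambi}, do not give this: the degree of~$F$ and the heights of its critical values can both be exponential in~$n$.

The transformations in our proof of Theorem~\ref{T:height} are defined over a field of exponential degree, so the algorithm cannot use them. It normalizes the maps at ramification points instead. This leaves a scaling ambiguity, and we keep the scalars as formal products of roots. To select the right component of each fiber product, we follow the orbit of one complex point to polynomial precision. Two devices used here, namely truncating an orbit with a bounded loss of precision per step and computing with formal rational combinations of logarithms, are used by M\"uller and Stoll~\cite{MS} for canonical heights.

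Section~\ref{small} fixes notation and contains a numerical estimate. Theorem~\ref{T:height} is proved in Section~\ref{heights}, and Section~\ref{radicals} deals with the formal scalars. In Section~\ref{grid} we study the grid. The algorithm and the proof of Theorem~\ref{T:main} follow in Section~\ref{algo}, and we close with two examples in Section~\ref{examples}.

\section{Small numbers and small maps}\label{small}

We fix an embedding $K\subset\Qb\subset\C$ and a bound $d\le s$ for the degrees of the $f_i$ and~$g_j$. For $0\le i\le n$ we set
\[ F_i=f_1\circ\dots\circ f_i\,,\qquad A_i=f_{i+1}\circ\dots\circ f_n\,, \]
so that $F=F_i\circ A_i$, $A_0=F$ and $A_n=x$. In the same way we write $G=G_j\circ B_j$.

The height of a rational function $\varphi=P/Q$ in lowest terms is the absolute logarithmic projective height of the vector of all coefficients of $P$ and~$Q$. We use the standard properties of heights~\cite[Chapter~1]{BG}. A root of a non-zero polynomial~$R$ has height at most $h(R)+\log2$. Hence for non-constant~$\varphi$ and $a\in\BP^1(\Qb)$ we have
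\begin{equation}\label{pullback}
h(a)\le h(\varphi(a))+h(\varphi)+\log4\,.
\end{equation}
If some positive power of $c\in\Qb^\times$ lies in a number field~$E$, then Liouville's inequality for that power gives
\begin{equation}\label{liouville}
\bigl|\log|c|\bigr|\le[E:\Q]\,h(c)\,.
\end{equation}

Distances on $\BP^1(\C)$ refer to the spherical metric $|dz|/(1+|z|^2)$. We use the following terms.
\begin{enumerate}[$\bullet$]
\item An algebraic number is \emph{small} if its degree and height are $s^{O(1)}$.
\item A non-constant rational function is \emph{small} if its degree, its height and the degree of its field of definition are $s^{O(1)}$.
\item A number $c\in\C^\times$ is \emph{moderate} if $\bigl|\log|c|\bigr|\le s^{O(1)}$.
\item Two points are \emph{far} from each other if their distance is at least $\exp(-s^{O(1)})$.
\end{enumerate}
All implied constants are absolute and effective. In particular, they never depend on the indices $i$ and~$j$.

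An algebraic number is \emph{explicit} if it is given by its minimal polynomial and an isolating rectangle of size polynomial in that of the polynomial. A rational function with monic denominator is explicit if its coefficients are. Thus a small object has an explicit description of length~$s^{O(1)}$, however it was computed. Given a bounded number of small explicit objects, one can in polynomial time construct the field they generate, compute and factor polynomials over it, adjoin a root, and approximate its elements~\cite{Lenstra,KLL}.

\begin{lemma}\label{L:lip}
Let $\varphi$ be a small rational function.
\begin{enumerate}[\upshape(i)]
\item The map $\varphi$ has a moderate Lipschitz constant.
\item Suppose that $w$ is far from all critical values of~$\varphi$. Then the points of $\varphi^{-1}(w)$ are far from each other and from the critical points. On a disc of moderate radius around~$w$, all branches of~$\varphi^{-1}$ have moderate Lipschitz constants.
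\end{enumerate}
\end{lemma}

\begin{proof}
Write $\varphi=(P:Q)$ with coprime binary forms of degree~$e$, one coefficient being~$1$, and let $J$ be their Jacobian determinant. At a point represented by a unit vector, the derivative of~$\varphi$ has norm
\[ \frac{|J|}{e\,(|P|^2+|Q|^2)}\,. \]
By~\eqref{liouville}, the resultant of $P$ and~$Q$ and the non-zero coefficients of $P$, $Q$ and~$J$ are moderate. So the denominator is moderate, and up to a moderate factor $|J|$ is the product of the distances to the $2e-2$ critical points. This proves~(i).

Let $\delta\le1$ be a moderate lower bound for the distance from~$w$ to the critical values, and consider the disc of radius~$\delta/2$ around~$w$. By~(i), its preimage is far from the critical points, so the derivative is moderate there. The covering is trivial over the disc. Hence the image of an arc joining two distinct points of $\varphi^{-1}(w)$ leaves the disc, and by~(i) the two points are far from each other.
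\end{proof}

\section{Heights of composition factors}\label{heights}

In this section the $f_i$ are as in Theorem~\ref{T:height}. Let $w_0$ be a positive integer that is neither a critical value of~$F$ nor one of the points~$F_i(\infty)$. Choose $\xi$ with $F(\xi)=w_0$ and set $a_i=A_i(\xi)$. Then $a_i$ is finite and, for $i\ge1$, not critical for~$f_i$. By~\eqref{pullback},
\begin{equation}\label{backward}
h(a_i)\le\log w_0+i(H+\log4)\,.
\end{equation}
The function $T=F-w_0$ is a local parameter at~$\xi$, and we expand all elements of~$\Qb(x)$ as Laurent series in~$T$.

Let $L$ be a number field containing~$\xi$ and the coefficients of the~$f_i$. For a place~$v$ of~$L$, we let $|{\cdot}|_v$ extend the usual absolute value on~$\Q_v$, and we set $n_v=[L_v:\Q_v]/[L:\Q]$. Discs are taken in a completed algebraic closure of~$L_v$. We first need a form of Eisenstein's theorem in which the contributions of the~$f_i$ add up.

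\begin{lemma}\label{L:eisenstein}
There are radii $0<r_v\le1$, almost all equal to~$1$, with
\[ \rho:=\sum_v n_v\log(1/r_v)\ll nd\,\bigl(n(H+1)+\log w_0\bigr), \]
such that on the disc $|T|_v<r_v$ each series~$A_i$ converges and satisfies $|A_i-a_i|_v\le1$.
\end{lemma}

\begin{proof}
Write $f_i=P/Q$, $Y=A_i-a_i$ and $Z=A_{i-1}-a_{i-1}$. Then
\[ P(a_i+Y)-(a_{i-1}+Z)\,Q(a_i+Y)=0\,. \]
Dividing by the coefficient $Q(a_i)f_i'(a_i)\ne0$ of~$Y$, we obtain
\[ Y=\sum_{k\ge2}p_kY^k+Z\sum_{k\ge0}q_kY^k . \]
Set $M_v=\max_k\{1,|p_k|_v,|q_k|_v\}$. By~\eqref{backward},
\[ \sum_vn_v\log M_v\ll d\,\bigl(n(H+1)+\log w_0\bigr). \]
Choose $M\in L$ with $|M|_v=M_v$. In the variables $\tilde Y=MY$ and $\tilde Z=M^2Z$, the equation has the same shape, with coefficients of absolute value at most~$1$. If $v$ is finite, then $\tilde Y$ is a series in~$\tilde Z$ with integral coefficients and no constant term. If $v$ is infinite, then this series is majorized by the solution $\frac14\bigl(1-\sqrt{1-8\tilde Z}\bigr)$ of $\tilde Y=(\tilde Y^2+\tilde Z)/(1-\tilde Y)$.

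Put $\lambda_{i,v}=M_v^2$ in the first case and $\lambda_{i,v}=8M_v^2$ in the second. In both cases, $Y(Z)$ converges for $|Z|_v<1/\lambda_{i,v}$ and satisfies $|Y|_v\le\lambda_{i,v}|Z|_v$ there. Since $A_0-a_0=T$, induction on~$i$ shows that $r_v=\prod_i\lambda_{i,v}^{-1}$ has the required properties.
\end{proof}

Let $\cK$ be a field between $\Qb(F)$ and~$\Qb(x)$. By L\"uroth's theorem it has a generator with a pole at~$\xi$. The pole is simple, because $T$ is a rational function of the generator. So there is a unique generator of the form
\[ \tau_\cK=T^{-1}+\sum_{k\ge1}c_kT^k . \]
For example, if $A_i=a_i+\alpha_1T+\alpha_2T^2+\cdots$, then
\begin{equation}\label{boundary}
\tau_{\Qb(A_i)}=\frac{\alpha_1}{A_i-a_i}+\frac{\alpha_2}{\alpha_1}\,,
\qquad\text{and}\qquad h(\alpha_k)\le k\rho
\end{equation}
by Lemma~\ref{L:eisenstein} and Cauchy's estimates. The next bound holds for all~$\cK$ at once.

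\begin{lemma}\label{L:univalent}
For every extension of~$v$ to~$\Qb$ and every $k\ge1$, we have $|c_k|_v\le r_v^{-k-1}$.
\end{lemma}

\begin{proof}
The series $x=A_n$ converges on $|T|_v<r_v$, so $\tau=\tau_\cK$ is meromorphic on this disc. We have $T=R(\tau)$ for a rational function~$R$. Therefore $\tau$ is injective and unramified on the disc, and its only pole is at $T=0$.

If $v$ is infinite, then $r_v\tau(r_v/z)=z+\sum c_kr_v^{k+1}z^{-k}$ is univalent for $|z|>1$. Gronwall's area theorem~\cite[Theorem~2.1]{Duren} gives $\sum k|c_k|_v^2r_v^{2k+2}\le1$.

If $v$ is finite, then $T\tau=1+\sum c_kT^{k+1}$ is analytic on the disc and has at most one zero, counted with multiplicity. It has no linear term. If $|c_k|_vr_v^{k+1}>1$ for some~$k$, then its Newton polygon would yield at least two zeros.
\end{proof}

\begin{prop}\label{P:height}
Let $\Qb(F)\subset\cK\subset\cK'\subset\Qb(x)$ with $[\cK':\cK]=e$, and write $\tau_\cK=u(\tau_{\cK'})$. Then $h(u)\le(2e+1)^2(\rho+2)$.
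\end{prop}

\begin{proof}
Write $\tau=\tau_\cK$, $\tau'=\tau_{\cK'}$ and $u=P/Q$ in lowest terms. Consider the linear conditions
\[ \tilde P(\tau')-\tau\,\tilde Q(\tau')=O(T^{e+1}) \]
on polynomials $\tilde P,\tilde Q$ of degree at most~$e$. Multiplication by~$Q(\tau')$ gives $(\tilde PQ-P\tilde Q)(\tau')=O(T)$, which forces $\tilde PQ=P\tilde Q$. So the solutions are the constant multiples of~$(P,Q)$, and the coefficients of a non-zero solution are, up to sign, minors of size~$2e+1$ of the system.

The entries of the system are coefficients of~$T^l$ in $\tau'^k$ and~$\tau\tau'^k$, with $k,l\le e$. By Lemma~\ref{L:univalent}, the series $T\tau$ and~$T\tau'$ are majorized by $(1-T/r_v)^{-1}$. Hence the entries are bounded by $r_v^{-2e-1}$ at the finite places and by $2^{3e+1}r_v^{-2e-1}$ at the infinite places. Expanding the minors, we find
\[ h(u)\le(2e+1)^2\rho+(2e+1)\bigl((3e+1)\log2+\log(2e+1)\bigr), \]
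and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:height}]
At most $n(2d-1)$ finite values are excluded for~$w_0$, so we can take $w_0\le2nd$. Apply Proposition~\ref{P:height} to $\cK=\Qb(u\circ V)$ and $\cK'=\Qb(V)$.
\end{proof}

\section{Radicals and scaled maps}\label{radicals}

A \emph{radical} is a number
\[ \gamma=\exp\Bigl(\sum_k e_k\Log\alpha_k\Bigr), \]
given by explicit $\alpha_k\in\Qb^\times$ and by rational numbers~$e_k$ written in binary. Here $\Log$ is the principal branch. Products, quotients and roots of radicals are formed on the exponents, and the sum in the exponential can be approximated in polynomial time.

The $\alpha_k$ may together generate a field of exponential degree, so an equality test needs some care. We use Ge's theorem~\cite{Ge}: given a number field, non-zero elements of it and integer exponents in binary, one can decide in polynomial time whether the power product equals~$1$. Multiplicative relations are treated without a common field by Combot~\cite{Combot}; we give a short proof of what we need.

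\begin{lemma}\label{L:radical}\strut
\begin{enumerate}[\upshape(i)]
\item Equality of radicals can be decided in polynomial time.
\item There is an algorithm that, given a radical~$\gamma$ and an integer~$S$, runs in time polynomial in~$S$ and the size of~$\gamma$, and either fails or returns~$\gamma$ in explicit form. It does not fail if $\gamma$ has degree and height at most~$S$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~(i) it suffices to test whether $\gamma=1$. Let $N$ be a common denominator of the~$e_k$. We first decide whether $\eta=\gamma^N=\prod\alpha_k^{Ne_k}$ is a root of unity.

Let $E$ be the Galois closure of the field generated by the~$\alpha_k$; we do not compute it. Let $V\subset E^\times\otimes\Q$ be the span of the conjugates of the~$\alpha_k$, equipped with a Galois-invariant positive definite inner product. Averaging over $\Gal(E/\Q(\alpha_l))$ is an orthogonal projection~$\pi_l$ of~$V$ that fixes~$\alpha_l$. If $\pi_l(\eta)=0$ for all~$l$, then $\eta$ is orthogonal to all~$\alpha_l$, hence to itself. So $\eta$ is a root of unity if and only if all $\pi_l(\eta)$ vanish. Now
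\[ \pi_l(\alpha_k)=N_{\Q(\alpha_k,\alpha_l)/\Q(\alpha_l)}(\alpha_k)\otimes\frac1{[\Q(\alpha_k,\alpha_l):\Q(\alpha_l)]} \]
can be computed in polynomial time. After clearing denominators, $\pi_l(\eta)$ is represented by a power product in the single field~$\Q(\alpha_l)$. A root of unity of degree at most~$D$ has order at most~$2D^2$. We therefore multiply the exponents by $(2(\deg\alpha_l)^2)!$ and apply Ge's theorem.

If $\eta$ is not a root of unity, then $\gamma\ne1$. Otherwise $\gamma$ has order at most~$2ND^2$, where $D=\prod\deg\alpha_k$. Then either $\gamma=1$ or $|\gamma-1|\ge2/(ND^2)$, and polynomially many digits decide which.

For~(ii), the algorithm of~\cite{KLL} finds the minimal polynomial of a number of degree and height at most~$S$ from $S^{O(1)}$ digits in polynomial time. We check that $\bigl|\log|\gamma|\bigr|$ is not larger than~\eqref{liouville} allows, run this algorithm, and verify its answer by~(i).
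\end{proof}

A \emph{scaled map} is a function $z\mapsto\gamma\,\varphi(z/\beta)$, given by radicals $\beta,\gamma$ and an explicit non-constant~$\varphi$. We call $\varphi$, and the scaled map, \emph{reduced} if
\begin{enumerate}[$\bullet$]
\item either $\varphi=z^a$ with $a\in\Z\setminus\{0\}$, in which case we call it \emph{monomial},
\item or $\varphi=P/Q$ with $P,Q$ monic and coprime and $P(1)Q(1)=0$.
\end{enumerate}
Every scaled map can be reduced. This is clear if $\varphi=cz^a$. Otherwise we choose a zero or pole $b\ne0,\infty$ of~$\varphi$, write $\varphi(bz)=c\,\tilde\varphi(z)$ with $\tilde\varphi$ reduced, and replace $(\gamma,\varphi,\beta)$ by $(c\gamma,\tilde\varphi,b\beta)$. For small~$\varphi$ this takes polynomial time, and $b$ and~$c$ are small.

In a monomial scaled map we can prescribe either one of the two radicals, because
\begin{equation}\label{shift}
\gamma\,(z/\beta)^a=\tilde\gamma\,(z/\tilde\beta)^a
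\qquad\text{whenever}\qquad \tilde\gamma/\gamma=(\tilde\beta/\beta)^a .
\end{equation}

\section{The grid of fiber products}\label{grid}

We begin with two computational tasks. The first is the well-known parametrization of rational curves, and we recall how it is done.

\begin{lemma}\label{L:param}
Let $\varphi$ and~$\psi$ be small and explicit. In polynomial time we can compute, for each irreducible component of genus~$0$ of the curve $\varphi(X)=\psi(Y)$, a birational parametrization $(X,Y)=(p(z),q(z))$ by small explicit functions, such that either $p(z)=z$ or both $0$ and~$\infty$ are critical points of~$p$.
\end{lemma}

\begin{proof}
Absolute factorization~\cite{Kaltofen} and the computation of Puiseux expansions to polynomial order~\cite{Chistov} take polynomial time. Let $\ell(X)Y^e+\cdots$ be an absolutely irreducible factor of the equation, and let $\Delta(X)$ be the discriminant of the minimal polynomial of~$\ell Y$. Choose a point of the component whose coordinate~$X_*$ is an integer of polynomial size with $\ell(X_*)\Delta(X_*)\ne0$. The genus is~$0$ if and only if there is a non-constant function~$z$ with a simple pole at this point and no other poles. Since $(X-X_*)z$ is then integral over~$\Qb[X]$, we have
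\[ z=\frac{\sum_{k<e}c_k(X)\,(\ell Y)^k}{(X-X_*)\,\Delta(X)} \]
with polynomials~$c_k$. Their degrees are $s^{O(1)}$ by Cramer's rule, because $z$ is regular above $X=\infty$. Regularity at the remaining places above $\infty$, $X_*$ and the roots of~$\Delta$ is a linear condition, which we read off from the Puiseux expansions. We solve for~$z$ over the field of definition of the component and the point. Then we obtain $p$ and~$q$ by linear algebra from expansions at that point.

If $\deg p=1$, we take $p(z)$ as the parameter. Otherwise $p$ has two distinct critical points, and we move them to $0$ and~$\infty$.
\end{proof}

Let $\Sigma$ consist of the points $F_i(0)$ and $F_i(\infty)$ for $0\le i\le n$, the points $F_i(c)$ with $c$ critical for~$f_i$, and the corresponding points for~$G$. This is a list of $N\ll s$ points containing all critical values of $F$ and~$G$.

\begin{lemma}\label{L:base}
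In polynomial time we can find a positive integer $w_0\ll s$ and a point $x_0\in\Q(\sqrt{-1})$ such that $w_0$ and~$F(x_0)$ are far from~$\Sigma$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:lip}, any composition of at most~$s$ of the given maps has a moderate Lipschitz constant. So we can approximate the points of~$\Sigma$ in polynomial time. The integers $1,\dots,N+1$ have mutual distances at least $8\delta$, where $\delta=\frac18(N+2)^{-2}$. One of them has distance at least~$4\delta$ from~$\Sigma$, so we can find one, $w_0$, at distance at least~$3\delta$. Starting from $\tilde a_0=w_0$, choose $\tilde a_i\in\Q(\sqrt{-1})$ approximating a solution of $f_i(x)=\tilde a_{i-1}$ to $s^{O(1)}$ bits. If the precision is large enough, then $x_0=\tilde a_n$ is mapped by~$F$ to within~$\delta$ of~$w_0$.
\end{proof}

\emph{For the rest of this section we assume that $F=G$.} Set
\[ \cK_{ij}=\Qb(A_i,B_j)\qquad(0\le i\le n,\ 0\le j\le m), \]
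and let $C_{ij}$ be the smooth rational curve with this function field. We have
\[ \cK_{i0}=\Qb(A_i),\qquad \cK_{0j}=\Qb(B_j),\qquad \cK_{nj}=\cK_{im}=\Qb(x). \]
For $i,j\ge1$, the field $\cK_{ij}$ is the compositum of $\cK_{i,j-1}$ and~$\cK_{i-1,j}$, and it has degree at most~$d$ over each of them. The group $\Gal(\Qb/K)$ acts on the coefficients and preserves every~$\cK_{ij}$. It therefore acts compatibly on the points of all~$C_{ij}$.

We apply Section~\ref{heights} to both decompositions of~$F$, with $w_0$ from Lemma~\ref{L:base} and the same~$\xi$. In both cases $\rho\le s^{O(1)}$. We write $\tau_{ij}=\tau_{\cK_{ij}}$.

A family of generators $z_{ij}$ of the~$\cK_{ij}$ is \emph{admissible} if $z_{i0}=A_i$, $z_{0j}=B_j$, and for all $i,j\ge1$,
\begin{enumerate}[$\bullet$]
\item either $z_{ij}$ is a constant multiple of~$z_{i,j-1}$,
\item or the zero and the pole of~$z_{ij}$ are ramification points of $C_{ij}\to C_{i,j-1}$.
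\end{enumerate}
A family that has been chosen in this way up to some stage can always be completed. We fix an admissible family; our bounds will not depend on it.

Call a point of~$C_{ij}$ \emph{special} if the value of~$F$ at it lies in~$\Sigma$. The ramification points and branch points of all maps in the grid are special, since they lie above critical values of~$F$. Consequently the zero and the pole of every~$z_{ij}$ are special.

\begin{lemma}\label{L:scale}
There are constant multiples $y_{ij}$ of~$z_{ij}$, with $y_{00}=F$, and extensions $L_{ij}/K$ of degree at most~$4d^2$, such that
\begin{enumerate}[\upshape(i)]
\item $y_{ij}$ is obtained from~$\tau_{ij}$ by a M\"obius transformation of height $s^{O(1)}$;
\item some positive power of~$y_{ij}$ lies in~$L_{ij}(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $i=0$ or $j=0$, take $y_{ij}=z_{ij}$ and $L_{ij}=K$, and use \eqref{backward} and~\eqref{boundary}. If $z_{ij}$ is a multiple of~$z_{i,j-1}$, then $\tau_{ij}=\tau_{i,j-1}$, and we keep $y_{i,j-1}$ and~$L_{i,j-1}$.

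In the remaining case write $\tau=\tau_{ij}$, let $P_0$ and~$P_\infty$ be the zero and the pole of~$z_{ij}$, and let $L_{ij}$ be their field of definition over~$K$. There are at most $2d-2$ ramification points, so $[L_{ij}:K]\le4d^2$. The numbers $\tau(P_0)$ and~$\tau(P_\infty)$ are finite, because $w_0\notin\Sigma$. They are critical points of the map expressing $\tau_{i,j-1}$ in terms of~$\tau$. By Proposition~\ref{P:height} they have height~$s^{O(1)}$.

Let $\Phi\subset C_{ij}$ be the fiber $F=w_0$, and let $D=\#\Phi$. This set is Galois stable and contains no special points. On~$\Phi$ we have $\tau_{00}=1/T=\infty$. We apply \eqref{pullback} and Proposition~\ref{P:height} along a path of $i+j$ edges from $(0,0)$ to~$(i,j)$. The losses add up, so $h(\tau(Q))\le s^{O(1)}$ for all $Q\in\Phi$. Now set
\[ y=\frac{\tau-\tau(P_0)}{\tau-\tau(P_\infty)}\,,\qquad
   c^D=\prod_{Q\in\Phi}y(Q)\,,\qquad y_{ij}=y/c\,. \]
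Then $h(c)\le\max_Qh(y(Q))\le s^{O(1)}$, which gives~(i). A conjugate of~$y_{ij}$ over~$L_{ij}$ has the same divisor as~$y_{ij}$, and the product of its values on~$\Phi$ is again~$1$. So it differs from~$y_{ij}$ by a $D$th root of unity, and $y_{ij}^D\in L_{ij}(x)$.
\end{proof}

We call $Z=c\,y_{ij}$ a \emph{good coordinate} at~$(i,j)$ if $c\ne0$ has height~$s^{O(1)}$ and $Z\in E(x)$ for a number field~$E$ of degree~$s^{O(1)}$. A power of~$c$ then lies in~$EL_{ij}$, so $c$ is moderate by~\eqref{liouville}. It is immediate from the definition that
\begin{equation}\label{quotient}
\text{the quotient of two good coordinates at $(i,j)$ is a small number.}
\end{equation}
The next lemma is the reason why sizes do not grow along the grid.

\begin{lemma}\label{L:reduced}
Suppose that $z_{ij}=\gamma\,\varphi(z_{kl}/\beta)$, where $\beta,\gamma\in\Qb^\times$ and $\varphi$ is reduced, not monomial and of degree at most~$d$. Then $\varphi$ is small, and $X=z_{kl}/\beta$ and $W=z_{ij}/\gamma$ are good coordinates.
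\end{lemma}

\begin{proof}
Write $y_{ij}=\chi(y_{kl})$, $X=y_{kl}/b$ and $W=y_{ij}/c$, so that $\varphi(z)=\chi(bz)/c$. By Proposition~\ref{P:height} and Lemma~\ref{L:scale}(i), we have $h(\chi)\le s^{O(1)}$. Since $\varphi$ is reduced, $b$ is a zero or pole of~$\chi$, and $c$ is the quotient of the leading coefficients of~$\chi(bz)$. Thus $b$, $c$ and~$\varphi$ have height~$s^{O(1)}$.

By Lemma~\ref{L:scale}(ii), the divisors of $z_{ij}$ and~$z_{kl}$ are defined over~$L_{ij}L_{kl}$. The point $X=1$ of~$C_{kl}$ lies above the zero or the pole of~$z_{ij}$. So it is defined over an extension~$E$ of~$L_{ij}L_{kl}$ of degree at most~$d$. The function~$X$ is determined by its divisor and this point, hence $X\in E(x)$. The divisor of $W=\varphi(X)$ is defined over~$E$, so the monic numerator and denominator of~$\varphi$ have coefficients in~$E$. It follows that $W\in E(x)$ as well.
\end{proof}

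\begin{lemma}\label{L:far}
If $Z$ is a good coordinate at~$(i,j)$, then $Z(x_0)$ is far from~$Z(P)$ for every special point $P\in C_{ij}$. In particular, $Z(x_0)$ is moderate.
\end{lemma}

\begin{proof}
Consider an edge $C_{kl}\to C_{k'l'}$ of the grid, and write $y_{k'l'}=\chi(y_{kl})$. As before, $h(\chi)\le s^{O(1)}$. If $\chi=cz^a$, then a power of~$c$ lies in~$L_{kl}L_{k'l'}$, so $c$ is moderate. Otherwise Lemma~\ref{L:reduced} shows that $\chi(z)=c\,\varphi(z/b)$ with $\varphi$ small and $b,c$ moderate. In both cases $\chi$ has a moderate Lipschitz constant.

Composing the maps along $i+j$ edges, we see that $F=y_{00}$ has a moderate Lipschitz constant as a function of~$y_{ij}$, and hence as a function of~$Z$. The claim follows because $F(x_0)$ is far from~$\Sigma$.
\end{proof}

\section{Comparing two compositions}\label{algo}

We no longer assume that $F=G$. The algorithm tries to construct reduced scaled maps $f_{ij}$ and~$g_{ij}$ with $f_{i0}=f_i$, $g_{0j}=g_j$ and
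\begin{equation}\label{square}
f_{i,j-1}\circ g_{ij}=g_{i-1,j}\circ f_{ij}\qquad(1\le i\le n,\ 1\le j\le m).
\end{equation}
It has two parameters $S$ and~$\kappa$. To \emph{make a radical explicit} means to apply Lemma~\ref{L:radical}(ii) with the bound~$S$. Numerical operations are carried out to $\kappa$ bits. If any step cannot be carried out, the algorithm returns `no'.

\begin{algo}\label{A:main}\strut
\begin{enumerate}[1.]\addtolength{\itemsep}{2mm}
\item Compute $x_0$ as in Lemma~\ref{L:base}, and approximations $\zeta_{i0}$ of~$A_i(x_0)$ and $\zeta_{0j}$ of~$B_j(x_0)$. Write $f_{i0}:=f_i$ and $g_{0j}:=g_j$ as reduced scaled maps.
\item For $i:=1$ to~$n$ and $j:=1$ to~$m$ do:
 \begin{enumerate}[a.]\addtolength{\itemsep}{1mm}
 \item Take copies $\gamma_1\varphi(z/\beta_1)$ of $f_{i,j-1}$ and $\gamma_2\psi(z/\beta_2)$ of $g_{i-1,j}$, and rewrite them so that $\gamma_1=\gamma_2$:
  \begin{itemize}
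  \item If neither is monomial, make $\lambda=\gamma_2/\gamma_1$ explicit and replace $(\gamma_2,\psi)$ by $(\gamma_1,\lambda\psi)$.
  \item If exactly one is monomial, adjust that one by~\eqref{shift}.
  \item If both are monomial, use~\eqref{shift} to change $\gamma_1$ and~$\gamma_2$ to a power of~$2$ within a factor~$2$ of~$|\zeta_{i-1,j-1}|$.
  \end{itemize}
 \item Compute the parametrizations $(p,q)$ of Lemma~\ref{L:param} for $\varphi(X)=\psi(Y)$.
 \item Among these $(p,q)$ and the solutions~$\zeta$ of $p(\zeta)=\zeta_{i,j-1}/\beta_1$, choose numerically those for which $q(\zeta)$ is closest to $\zeta_{i-1,j}/\beta_2$. Set $\zeta_{ij}:=\zeta$.
 \item Set $g_{ij}:=\beta_1p$ and $f_{ij}:=\beta_2q$, and reduce both.
 \end{enumerate}
\item If some $f_{im}$ or~$g_{nj}$ has degree greater than~$1$, return `no'. Otherwise all $g_{nj}$ are multiples of~$z$. Compute $G^*:=g_{n1}\circ\dots\circ g_{nm}$.
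\item Compute $F^*:=f_{1m}\circ\dots\circ f_{nm}$ from left to right. To compose $\gamma_1\varphi(z/\beta_1)$ with $\gamma_2\psi(z/\beta_2)$, first arrange that $\beta_1=\gamma_2$. Use~\eqref{shift} for this if one of the maps is monomial; otherwise make $\gamma_2/\beta_1$ explicit and absorb it into~$\psi$. Then reduce $\gamma_1(\varphi\circ\psi)(z/\beta_2)$.
\item If $F^*$ is a multiple of~$z$ and Lemma~\ref{L:radical}(i) shows that $F^*=G^*$, return `yes'. Otherwise return `no'.
\end{enumerate}
\end{algo}

A positive answer does not depend on the quality of the approximations.

\begin{prop}\label{P:sound}
If Algorithm~\ref{A:main} returns `yes', then $F=G$.
\end{prop}

\begin{proof}
All operations on scaled maps are exact. Whichever choice is made in step~2c, we have $\varphi\circ p=\psi\circ q$, so~\eqref{square} holds. These relations together give $F\circ G^*=G\circ F^*$. Since $F^*=G^*$ is invertible, $F=G$.
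\end{proof}

\begin{prop}\label{P:complete}
There are absolute constants $c_1,c_2,c_3$ with the following property. If $F=G$, then Algorithm~\ref{A:main} with $S=s^{c_1}$ and $\kappa=s^{c_2}$ returns `yes' after at most $s^{c_3}$ bit operations.
\end{prop}

\begin{proof}
Put $z_{i0}=A_i$ and $z_{0j}=B_j$. We show by induction that pass~$(i,j)$ of step~2 succeeds and determines a generator~$z_{ij}$ of~$\cK_{ij}$ with the following properties.
\begin{enumerate}[(a)]
\item The generators obtained so far belong to an admissible family, and
\[ z_{i-1,j}=f_{ij}(z_{ij}),\qquad z_{i,j-1}=g_{ij}(z_{ij}). \]
\item The number $z_{ij}(x_0)$ is moderate, and $|\zeta_{ij}-z_{ij}(x_0)|\le2^{-\kappa}\Lambda^{i+j+1}$. Here $\Lambda\ge2$ is a moderate number that does not depend on $i$, $j$ or~$\kappa$.
\end{enumerate}
Only the error bound in~(b) accumulates from pass to pass. All other bounds are obtained afresh from Section~\ref{grid}. So we can fix $c_1$ first, then~$\Lambda$, and then choose $c_2$ so large that all errors are below the separation bounds used in the argument.

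On the boundary, (b) holds because $F_i$ and~$G_j$ have moderate Lipschitz constants and $F(x_0)=G(x_0)$ is far from their values at $0$ and~$\infty$.

\smallskip
\emph{Step 2a.} By~(a) and Lemma~\ref{L:reduced}, the reduced functions $\varphi$ and~$\psi$ are small. If neither is monomial, then $z_{i-1,j-1}/\gamma_1$ and $z_{i-1,j-1}/\gamma_2$ are good coordinates. So $\lambda$ is small by~\eqref{quotient}, and it is found if $c_1$ is large enough. After this step, $\varphi$ and~$\psi$ are still small. Set
\[ X=z_{i,j-1}/\beta_1,\qquad Y=z_{i-1,j}/\beta_2,\qquad
   W=z_{i-1,j-1}/\gamma_1=\varphi(X)=\psi(Y). \]
We claim that $W(x_0)$ is moderate and far from the critical values of~$\psi$. If $\varphi$ or~$\psi$ is not monomial, then $W$ is a good coordinate, and this follows from Lemma~\ref{L:far}. If both are monomial, then $\frac14\le|W(x_0)|\le4$, and the critical values lie in~$\{0,\infty\}$. Moreover, $X$ is either a good coordinate or satisfies $X^a=W$ with $a\ne0$. Hence $X(x_0)$ is moderate, and so is~$\beta_1$. The same holds for $Y(x_0)$ and~$\beta_2$.

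\smallskip
\emph{Step 2b.} The functions $X$ and~$Y$ generate~$\cK_{ij}$. So the image of $x\mapsto(X,Y)$ is a component of genus~$0$ of the curve $\varphi(X)=\psi(Y)$. If $(p,q)$ is its parametrization, then there is a unique generator~$z_{ij}$ of~$\cK_{ij}$ with $X=p(z_{ij})$ and $Y=q(z_{ij})$. The normalization in Lemma~\ref{L:param} is exactly the admissibility condition. Thus (a) holds if step~2c selects this component.

\smallskip
\emph{Step 2c.} At a point of the curve whose second coordinate is not critical for~$\psi$, the curve is locally the graph of a function of the first coordinate. This has two consequences.

First, for every listed parametrization~$(p,q)$, the map~$\varphi$ sends the critical values of~$p$ to critical values of~$\psi$. By Lemma~\ref{L:lip}(i), $X(x_0)$ is therefore far from the critical values of~$p$. By Lemma~\ref{L:lip} again, an error in~$X(x_0)$ changes the solutions of $p(\zeta)=X(x_0)$, and the values~$q(\zeta)$, by at most a moderate multiple of that error.

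Second, all points of the curve above~$X(x_0)$ are smooth. Hence different choices of a component and a solution~$\zeta$ give different points $q(\zeta)\in\psi^{-1}(W(x_0))$. These points are far from each other by Lemma~\ref{L:lip}(ii).

It follows that step~2c selects the correct component, together with an approximation of~$z_{ij}(x_0)$. If $p(z)=z$, then $z_{ij}(x_0)=X(x_0)$. Otherwise $z_{ij}(x_0)$ is far from the critical points $0$ and~$\infty$ of~$p$. In both cases it is moderate. At moderate points, absolute and spherical errors differ by a moderate factor. So the error grows by at most a moderate factor in this pass, which proves~(b).

\smallskip
\emph{Steps 3 to 5.} Since $\cK_{im}=\cK_{nj}=\Qb(x)$, all $f_{im}$ and~$g_{nj}$ have degree~$1$. The partial composition $f_{1m}\circ\dots\circ f_{im}$ expresses $z_{0m}$ in terms of~$z_{im}$. By Lemma~\ref{L:reduced}, its reduced form is small. If neither it nor $f_{i+1,m}$ is monomial, then $z_{im}/\beta_1$ and $z_{im}/\gamma_2$ are good coordinates, so $\gamma_2/\beta_1$ is small. Hence step~4 succeeds. Finally,
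\[ F^*(z_{nm})=z_{0m}=x=z_{n0}=G^*(z_{nm}), \]
so $F^*=G^*$ and the answer is `yes'.

\smallskip
\emph{Running time.} Steps 2 to~4 consist of $O(nm)$ passes. Each pass starts from small explicit functions, with the uniform bound of Lemma~\ref{L:reduced}, and adds a bounded number of small explicit numbers to those occurring in radicals. New radicals arise from old ones by a bounded number of products, quotients, $a$th powers and $a$th roots with $|a|\le d$. The powers of~$2$ in step~2a have exponents of absolute value~$s^{O(1)}$ by~(b). If we write all exponents over a common denominator, their bit length therefore grows by $O(\log s)$ per pass. So all radicals have size~$s^{O(1)}$, and by Lemmas \ref{L:radical}, \ref{L:param} and~\ref{L:base} every step takes polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Run Algorithm~\ref{A:main} with the parameters of Proposition~\ref{P:complete}, and answer `no' if it has not stopped after $s^{c_3}$ bit operations. The answer is correct by Propositions \ref{P:sound} and~\ref{P:complete}.
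\end{proof}

\section{Examples}\label{examples}

We have not implemented the algorithm or tried to optimize the exponent. The following examples show the roles of its numerical and exact parts.

\begin{ex}
Let $c\ne0$ and take
\[ f_1=x^2,\quad f_2=x(x^2+c),\qquad g_1=x(x+c)^2,\quad g_2=x^2 . \]
Both compositions equal $x^2(x^2+c)^2$. We ignore the normalizations. The first square is the irreducible curve $X^2=Y(Y+c)^2$, parametrized by $(t(t^2+c),t^2)$. The two adjacent squares are
\[ t^2=x^2\qquad\text{and}\qquad x(x^2+c)=t(t^2+c). \]
The first consists of the lines $t=\pm x$. The second consists of the line $t=x$ and the conic $x^2+xt+t^2+c=0$. All four components have genus~$0$, so the genus does not tell us which to take. The approximate orbit of~$x_0$ selects $t=x$ in both cases.
\end{ex}

\begin{ex}
Let $m=n$, $f_i=c_ix^2$ and $g_i=c_i'x^2$ with $c_i,c_i'\in\Q^\times$. Then $F/G$ is the constant $\prod_i(c_i/c_i')^{2^{i-1}}$. To decide numerically whether it equals~$1$, the known lower bounds for linear forms in logarithms would require a precision exponential in~$n$. In Algorithm~\ref{A:main} all maps in the grid are monomial, and the question is settled exactly by Lemma~\ref{L:radical}(i).
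\end{ex}

\begin{rk}
The functions in Theorem~\ref{T:main} must be non-constant and have algebraic coefficients. In particular, the theorem does not provide a test for the equality of two values $F(a)$ and~$G(b)$.
\end{rk}

\begin{thebibliography}{99}

\bibitem{BHPT} J.\,P. Bell, K. Huang, W. Peng and T.\,J. Tucker, \emph{A Tits alternative for endomorphisms of the projective line}, J. Eur. Math. Soc. \textbf{26} (2024), 4903--4922.

\bibitem{BenOrCleve} M. Ben-Or and R. Cleve, \emph{Computing algebraic formulas using a constant number of registers}, SIAM J. Comput. \textbf{21} (1992), 54--58.

\bibitem{BiluStrambi} Yu.\,F. Bilu and M. Strambi, \emph{Quantitative Riemann existence theorem over a number field}, arXiv:0809.0345.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{Chistov} A.\,L. Chistov, \emph{Polynomial complexity of the Newton--Puiseux algorithm}, MFCS 1986, Lecture Notes in Comput. Sci. \textbf{233}, 247--255.

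\bibitem{Combot} T. Combot, \emph{Computing linear relations between polynomial roots}, Math. Comp., 2025.

\bibitem{Cornulier} Y. Cornulier, \emph{Sofic profile and computability of Cremona groups}, Michigan Math. J. \textbf{62} (2013), 823--841.

\bibitem{Dehornoy} P. Dehornoy, \emph{The subword reversing method}, Internat. J. Algebra Comput. \textbf{21} (2011), 71--118.

\bibitem{Duren} P.\,L. Duren, \emph{Univalent functions}, Springer, 1983.

\bibitem{Ge} G. Ge, \emph{Testing equalities of multiplicative representations in polynomial time}, Proc. 34th FOCS (1993), 422--426.

\bibitem{Hindes} W. Hindes, \emph{Semigroups of homotheties, monomials, and polynomials under composition}, arXiv:2612.06467.

\bibitem{IbarraMoran} O.\,H. Ibarra and S. Moran, \emph{Probabilistic algorithms for deciding equivalence of straight-line programs}, J. ACM \textbf{30} (1983), 217--228.

\bibitem{JiangZieve} Z. Jiang and M.\,E. Zieve, \emph{Functional equations in polynomials}, arXiv:2008.09554.

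\bibitem{KI} V. Kabanets and R. Impagliazzo, \emph{Derandomizing polynomial identity tests means proving circuit lower bounds}, Comput. Complexity \textbf{13} (2004), 1--46.

\bibitem{Kaltofen} E. Kaltofen, \emph{Effective Noether irreducibility forms and applications}, J. Comput. System Sci. \textbf{50} (1995), 274--295.

\bibitem{KLL} R. Kannan, A.\,K. Lenstra and L. Lov\'asz, \emph{Polynomial factorization and nonrandomness of bits of algebraic and some transcendental numbers}, Math. Comp. \textbf{50} (1988), 235--250.

\bibitem{Lenstra} A.\,K. Lenstra, \emph{Factoring polynomials over algebraic number fields}, EUROCAL 1983, Lecture Notes in Comput. Sci. \textbf{162}, 245--254.

\bibitem{MS} J.\,S. M\"uller and M. Stoll, \emph{Computing canonical heights on elliptic curves in quasi-linear time}, LMS J. Comput. Math. \textbf{19} (2016), suppl.~A, 391--405.

\bibitem{Pakovich} F. Pakovich, \emph{Tame rational functions: decompositions of iterates and orbit intersections}, arXiv:2001.05818.

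\bibitem{Ritt} J.\,F. Ritt, \emph{Prime and composite polynomials}, Trans. Amer. Math. Soc. \textbf{23} (1922), 51--66.

\bibitem{Schwartz} J.\,T. Schwartz, \emph{Fast probabilistic algorithms for verification of polynomial identities}, J. ACM \textbf{27} (1980), 701--717.

\bibitem{ZieveMueller} M.\,E. Zieve and P. M\"uller, \emph{On Ritt's polynomial decomposition theorems}, arXiv:0807.3578.

\end{thebibliography}

\end{document}
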